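\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\newcommand{\cU}{\mathcal{U}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\QU}{\mathcal{Q}^{\mathcal{U}}}

\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\HH}{\mathrm{H}}

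\title[MF amalgamated free products]{MF amalgamated free products over amenable subgroups and nuclear $C^*$-subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Hayes's conjecture for exact groups: an amalgamated free product of two exact MF groups over an amenable subgroup is MF. The result extends to graphs of groups and to coarsely embeddable vertex groups, and it holds for arbitrary MF vertex groups when the edge groups are torsion-free, amenable, and of rational homological dimension at most three. Consequently, all graphs of amenable groups and all compact $3$-manifolds have MF fundamental group. The proof combines a necessary and sufficient condition for a reduced free product amalgamated over a nuclear $C^*$-algebra to be MF with a method for prescribing the $K$-theory of matrix approximations.
\end{abstract}
\maketitle

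\section{Introduction}
The MF property for C*-algebras is due to Blackadar and Kirchberg \cite{BK}. We are concerned with its tracial form. Let $\cQ$ be the universal UHF algebra, $\tr$ its trace, and $\QU$ its norm ultrapower along a free ultrafilter $\cU$ on $\N$. If $A$ is a separable unital C*-algebra with a faithful tracial state $\tau$, let us call a unital trace preserving *-homomorphism
$$
\pi\colon (A,\tau)\to(\QU,\tr^{\cU})
$$
a \emph{model} of $A$. The pair $(A,\tau)$ is MF if it has a model. A model of a countable group $G$ is a model of $C_r^*(G)$ with its canonical trace, and $G$ is MF if it has one. If some model is induced by a sequence of finite dimensional unitary representations, then $G$ is called PMF.

Free groups are MF by \cite{HT}, amenable groups by \cite{TWW}, and right-angled Artin groups by \cite{MT}. The class is closed under free products \cite{Hayes}; see \cite{RS,GKMP,GK,GKM} for further examples. Hyperlinear groups and sofic groups are closed under amalgamation over amenable subgroups \cite{BDJ,ES,Paunescu}, and in 2018 Hayes conjectured the same for MF groups \cite[Conjecture 1.2]{SchMF}: if $G_1$ and $G_2$ are MF and $H$ is amenable, then $G_1*_HG_2$ should be MF. Schafhauser proved this when $G_1$ and $G_2$ are amenable and $H$ is normal in both \cite{SchMF}. Gao, Junge, Kunnawalkam Elayavalli, Patchell and Robert used their theory of selfless conditional expectations to prove it for doubles $G*_HG$, where the two embeddings of $H$ coincide \cite[Corollary 8.8]{GJKPR}. Doubles over separable subgroups had been treated in \cite{GKMP}.

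In this article the two groups, and the two embeddings of $H$, are unrelated. We also allow HNN extensions.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be the fundamental group of a countable graph of countable groups, with MF vertex groups and amenable edge groups. Suppose that each vertex group $G$ satisfies at least one of the following conditions.
\begin{enumerate}[(i)]
\item
$G$ has a $\gamma$-element. This holds if $G$ embeds coarsely in a Hilbert space, and in particular if $G$ is exact.
\item
$G$ is finitely generated and PMF.
\item
Every edge subgroup $H\leq G$ is torsion-free, and $\HH_{4k}(H;\Q)\to\HH_{4k}(G;\Q)$ is zero for all $k\geq1$.
\end{enumerate}
Then $\Gamma$ is MF.
\end{theorem}

By (i), Hayes's conjecture is true for all exact groups $G_1,G_2$ and all amenable $H$. By (iii), it is true for all MF groups $G_1,G_2$ when $H$ is, for instance, $\Z$, $\Z^2$ or $\Z^3$. We do not prove the conjecture in complete generality. A counterexample would have to involve an MF group failing all three conditions, and in particular an MF group with no coarse embedding in a Hilbert space. Remark \ref{rem:remaining} describes what is missing.

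\begin{corollary}\label{cor:examples}
The following groups are MF:
\begin{enumerate}[(i)]
\item
the fundamental group of any countable graph of countable amenable groups;
\item
the fundamental group of any compact connected $3$-manifold.
\end{enumerate}
\end{corollary}

Part (i) removes the normality assumption from Schafhauser's theorem. It covers all generalized Baumslag--Solitar groups, and also the Baumslag--Gersten group, all of whose finite quotients are cyclic. Part (ii) was known for non-positively curved manifolds through virtual specialness \cite{MT,GKMP}, which is not available for general graph manifolds.

Theorem \ref{thm:main} rests on two results about C*-algebras. The first one determines when a reduced free product amalgamated over a nuclear subalgebra is MF.

\begin{theorem}\label{thm:criterion}
Let $(A_1,\tau_1)$ and $(A_2,\tau_2)$ be separable unital C*-algebras with faithful tracial states that agree on a common unital nuclear C*-subalgebra $B$. Let $E_i\colon A_i\to B$ be trace preserving conditional expectations. The following are equivalent:
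\begin{enumerate}[(i)]
\item
The reduced amalgamated free product $A_1*_BA_2$, with its canonical trace, is MF.
\item
There are models of $A_1$ and $A_2$ that agree on $B$.
\end{enumerate}
If $B$ satisfies the UCT, they are also equivalent to:
\begin{enumerate}
\item[(iii)]
There are models of $A_1$ and $A_2$ that induce the same map on $K_0(B)$.
\end{enumerate}
\end{theorem}

Taking $A_1=A_2$ gives \cite[Theorem 8.7]{GJKPR} with ``nuclear'' in place of ``real nuclear''. Full amalgamated free products are treated by Shulman in \cite{Shulman}.

Condition (iii) is where the operator norm problem departs from its tracial analogue. Two models of $B$ need not be unitarily equivalent, because $K_0(\QU)$ records differences of ranks that are negligible compared with the dimension. The winding number of Voiculescu's almost commuting unitaries is an example. Our second result shows that these invariants can be changed at will, as long as they are visible to $K$-homology.

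\begin{theorem}\label{thm:prescribe}
Let $(A,\tau)$ be MF, and let $\Lambda\subseteq K_0(A)$ be a subgroup containing $[1]$. Suppose that for every $x\in\Lambda$ of infinite order there is $z\in KK(A,\cQ)$ with $z_*(x)\neq0$. Then every homomorphism $f\colon\Lambda\to K_0(\QU)$ such that
$$
f([1])=[1],\qquad \tr^{\cU}_*\circ f=\tau_*|_\Lambda
$$
is induced by a model of $A$.
\end{theorem}

For amenable traces on exact C*-algebras satisfying the UCT, this is part of Schafhauser's existence theorem \cite[Section 4]{SchAF}. The traces that we need are not amenable. Instead of constructing a model from scratch, we modify a given one inside the ideal of trace zero elements of $\QU$. The $\gamma$-element serves to verify the hypothesis on $\Lambda$. Kubota \cite{Kubota} and Dadarlat \cite{Dadarlat} used it for a related purpose, to obtain almost flat bundles from quasidiagonal representations.

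\subsection*{Organization of the paper}
Section \ref{sec:prelim} fixes notation and recalls the results that we use. Section \ref{sec:real} shows that nuclear C*-algebras are real nuclear with respect to every faithful trace. Theorem \ref{thm:criterion} is proved in Section \ref{sec:amalgamation}, and Theorem \ref{thm:prescribe} in Section \ref{sec:K}. Section \ref{sec:groups} contains the applications to groups.

\section{Preliminaries}\label{sec:prelim}
Groups are countable and discrete, amalgamated free products of C*-algebras are reduced, and inner products are linear in the second variable. A C*-algebra whose models we discuss is always separable and unital, with a fixed faithful tracial state. In particular, models are injective.

By a \emph{diagonal argument} we mean an application of Kirchberg's $\epsilon$-test \cite[Lemma A.1]{Kirchberg}: countably many conditions on bounded representing sequences, each asking that the limit along $\cU$ of a nonnegative coordinatewise quantity be zero, can be satisfied simultaneously if every finite subfamily can be satisfied approximately.

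\subsection{The $K$-theory of models}
Projections in matrices over $\QU$ lift to sequences of projections, and projections in matrices over $\cQ$ are classified by their traces. Hence $\QU$ has cancellation of projections, and $K_0(\QU)$ is the $\Q$-vector space of bounded sequences of rational numbers, modulo equality on a set in $\cU$. The map $\tr^{\cU}_*\colon K_0(\QU)\to\R$ is the limit along $\cU$. It is surjective, and we denote its kernel by $I$. Each element of $I$ has the form $\pm[e]$, where $e\in\QU$ is a projection with $\tr^{\cU}(e)=0$.

\begin{lemma}\label{lem:local}
Let $\Lambda\subseteq K_0(A)$ be a subgroup and $f\colon\Lambda\to K_0(\QU)$ a homomorphism. If the restriction of $f$ to each finitely generated subgroup is induced by a model of $A$, then so is $f$.
\end{lemma}

\begin{proof}
The group $\Lambda$ is countable. For $x\in\Lambda$, write $x=[p]-[q]$ and $f(x)=[p']-[q']$. By cancellation, $\pi_*(x)=f(x)$ if and only if there is a partial isometry from $\pi(p)\oplus q'$ to $\pi(q)\oplus p'$. Apply a diagonal argument whose unknowns are these partial isometries and the values of $\pi$ on a countable dense subset of $A$.
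\end{proof}

We need the following case of Schafhauser's uniqueness theorem \cite[Proposition 4.3]{SchAF}. The fullness assumption made there holds for models, since a positive element of $\QU$ with nonzero trace is full.

\begin{theorem}[Schafhauser]\label{thm:uniqueness}
Let $B$ be a separable unital nuclear C*-algebra satisfying the UCT, with a faithful tracial state. Two models of $B$ that induce the same map $K_0(B)\to K_0(\QU)$ are unitarily equivalent.
\end{theorem}

By \cite[Proposition 10.7]{Tu99}, this applies to $B=C_r^*(H)$ for every amenable group $H$.

\subsection{Semicircular elements over $\cQ$}\label{subsec:semicircular}
Let $\cT$ be the Toeplitz-Pimsner C*-algebra of the correspondence $\bigoplus_{k\in\N}L^2(\cQ,\tr)\otimes\cQ$ over $\cQ$. It is generated by $\cQ$ and creation operators $\ell_k$ such that
\begin{equation}\label{eq:toeplitz}
\ell_k^*x\ell_l=\delta_{kl}\tr(x),\qquad x\in\cQ.
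\end{equation}
Let $\varphi$ be the state obtained by composing the vacuum expectation with $\tr$. Its GNS vector $\Omega$ satisfies $\ell_k^*x\Omega=0$ for $x\in\cQ$. Put $s_k=\ell_k+\ell_k^*$ and $\cS=C^*(\cQ,s_1,s_2,\ldots)$. Then $(\cS,\varphi)$ is the reduced free product of $(\cQ,\tr)$ with the C*-algebra of a free semicircular family (see \cite{Shlyakhtenko} or \cite[Lemma 7.2]{GJKPR}), and $\varphi|_{\cS}$ is a faithful trace.

We work with the inclusions $\QU\subseteq\cS^{\cU}\subseteq\cT^{\cU}$, viewing $\ell_k$ and $s_k$ as constant sequences. Relation \eqref{eq:toeplitz} remains true for $x\in\QU$, with $\tr^{\cU}$ in place of $\tr$. The next lemma is a form of the selflessness of $\cQ$, in the sense of Robert \cite{Robert}.

\begin{lemma}\label{lem:retraction}
For every separable unital C*-subalgebra $D\subseteq\cS^{\cU}$ there is a unital trace preserving *-homomorphism $r\colon D\to\QU$ that is the identity on $D\cap\QU$.
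\end{lemma}

\begin{proof}
If $M_d\subseteq\cQ$ is a unital matrix subalgebra, then $C^*(M_d,s_1,s_2,\ldots)$ is the algebra of $d\times d$ matrices over the C*-algebra of a free semicircular family, which is MF by \cite{HT}. Passing to an increasing union, we see that $\cS$ has a model. All unital embeddings $\cQ\to\QU$ are unitarily equivalent, so we may assume that this model restricts to the diagonal embedding on $\cQ$.

It follows that, given $x_1,\ldots,x_n\in\cS$ and finitely many *-polynomials, there are $x_1',\ldots,x_n'\in\cQ$ with $\|x_j'\|\leq\|x_j\|$, and with $x_j'=x_j$ whenever $x_j\in\cQ$, such that the norms and traces of these polynomials at the two tuples differ by less than $1/n$.

Choose a dense sequence $(d_j)_j$ in $D$ that includes $1$ and a dense subset of $D\cap\QU$. Represent $d_j$ by a bounded sequence $(d_{j,n})_n$ in $\cS$, taken in $\cQ$ if $d_j\in\QU$. Enumerate the *-polynomials over $\Q[i]$ so that the first $n$ involve only the first $n$ variables. Apply the previous paragraph to $d_{1,n},\ldots,d_{n,n}$ and the first $n$ polynomials. The assignment $d_j\mapsto[(d_{j,n}')_n]$ preserves norms and traces of *-polynomials, and so extends to the required map.
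\end{proof}

\subsection{Induced representations of amalgamated free products}\label{subsec:induced}
Let $(A,E)=(A_1,E_1)*_B(A_2,E_2)$, where $E_1$ and $E_2$ have faithful GNS representations. We refer to \cite[Section 4.7]{BO} and \cite[Section 1]{BD} for the following facts. Write
$$
X_i=L^2(A_i,E_i)=B\oplus X_i^\circ .
$$
There is a conditional expectation $A\to A_i$ that vanishes on every alternating product of elements of $\ker E_1$ and $\ker E_2$ with at least one factor from $\ker E_{3-i}$. Using $E$ and these expectations, a representation $K$ of $B$ and a representation $W$ of $A_i$ induce representations of $A$ on
\begin{align*}
\operatorname{Ind}_BK&=K\oplus\bigoplus X_{i_r}^\circ\otimes_B\cdots\otimes_BX_{i_1}^\circ\otimes_BK,\\
\operatorname{Ind}_{A_i}W&=W\oplus\bigoplus_{i_1\neq i}X_{i_r}^\circ\otimes_B\cdots\otimes_BX_{i_1}^\circ\otimes_BW,
\end{align*}
where the sums run over nonempty alternating sequences of indices. Say that a summand beginning with $X_{i_r}^\circ$ has type $i_r$, that $W$ has type $i$, and that $K$ has no type. If a summand $Y$ does not have type $j$, then $A_j$ acts on $Y\oplus(X_j^\circ\otimes_BY)=X_j\otimes_BY$ by left multiplication. On $W$, the algebra $A_i$ acts by the given representation.

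\section{Nuclearity and real nuclearity}\label{sec:real}
Let $B$ be a separable unital C*-algebra with a faithful tracial state $\tau$. Let $Z$ be the algebraic direct sum of countably many copies of the bimodule $B\odot B$, and write $(x\otimes y)_k$ for a tensor in the $k$-th copy. Define
$$
\langle(x\otimes y)_k,(x'\otimes y')_l\rangle=\delta_{kl}\,\tau(x^*x')\,y^*y',
\qquad
(x\otimes y)_k^\sharp=(y^*\otimes x^*)_k .
$$
Then $(a\xi b)^\sharp=b^*\xi^\sharp a^*$. We call $\xi$ \emph{real} if $\xi^\sharp=\xi$. We use the norms $\|\xi\|=\|\langle\xi,\xi\rangle\|^{1/2}$ and $\|\xi\|_2=\tau(\langle\xi,\xi\rangle)^{1/2}$. Both are contractive bimodule norms. The involution is isometric for the second, but is in general unbounded for the first.

In the terminology of \cite[Remark 8.2]{GJKPR}, the next proposition says that a faithful trace on a nuclear C*-algebra is real relatively nuclear.

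\begin{proposition}\label{prop:real}
Suppose that $B$ is nuclear. For every finite set $F\subseteq B$ and $\epsilon>0$, there is a real vector $\xi\in Z$ such that $\|\langle\xi,b\xi\rangle-b\|<\epsilon$ for all $b\in F$.
\end{proposition}

For $B=C_r^*(H)$ with $H$ amenable, one can take $\xi=|S|^{-1/2}\sum_{h\in S}\lambda_h\otimes\lambda_h^*$ for a F{\o}lner set $S$. In general, we first find a real vector that works up to a remainder of small trace, and then correct the remainder.

\begin{proof}
\emph{Step 1.} There are real $\zeta_n\in Z$ with $\|\zeta_n\|\leq1$, $\|\zeta_n\|_2\to1$, and $\|b\zeta_n-\zeta_nb\|_2\to0$ for all $b\in B$.

The von Neumann algebra $N=\pi_\tau(B)''$ is hyperfinite \cite{Connes}. Let $C\subseteq N$ be a finite dimensional unital subalgebra with matrix units $e^k_{ij}$ and trace preserving expectation $E_C$. Allowing coefficients in $N$ for the moment, put
$$
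\zeta_C=\sum_{k,i}\tau(e^k_{11})^{-1/2}\big(e^k_{i1}\otimes(e^k_{i1})^*\big)_k .
$$
This vector is real, commutes with $C$, and satisfies $\langle\zeta_C,\zeta_C\rangle=1$. Hence
$$
\|b\zeta_C-\zeta_Cb\|_2\leq2\|b-E_C(b)\|_2 .
$$
The row $(e^k_{i1})_{k,i}$ is a contraction. By Kaplansky's theorem, it is a $\|\cdot\|_2$-limit of contractive rows $(x^k_i)_{k,i}$ over $B$. Replacing $e^k_{i1}$ by $x_i^k$ in the tensors above gives real vectors $\zeta\in Z$ that converge to $\zeta_C$ in $\|\cdot\|_2$. They satisfy
$$
\langle\zeta,\zeta\rangle=\sum_{k,i,j}g^k_{ij}\,x_i^k(x_j^k)^*\leq\max_k\|g^k\|,
\qquad
g^k_{ij}=\frac{\tau((x_i^k)^*x_j^k)}{\tau(e^k_{11})},
$$
and the scalar matrices $g^k$ converge to identity matrices. Rescaling, and letting $C$ vary, we obtain the $\zeta_n$.

\emph{Step 2.} There are real $\xi_n\in Z$ with $\|\xi_n\|\leq1$, $\|\xi_n\|_2\to1$, and $\|b\xi_n-\xi_nb\|\to0$ for all $b\in B$.

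By Haagerup's theorem \cite[Theorem 3.1]{Haagerup}, $B$ has an approximate diagonal in the convex hull of $\{y\otimes y^*:\|y\|\leq1\}$. Thus, given a finite set $F'\subseteq B$ and $\delta>0$, there are $y_1,\ldots,y_m\in B$ with $\sum_j\|y_j\|^2\leq1$ such that
$$
\Big\|\sum_jy_jy_j^*-1\Big\|<\delta,\qquad
\Big\|\sum_j(by_j\otimes y_j^*-y_j\otimes y_j^*b)\Big\|_\wedge<\delta\quad(b\in F'),
$$
where $\|\cdot\|_\wedge$ is the projective tensor norm. The vector $\xi=\sum_jy_j\zeta_ny_j^*$ is real, has norm at most $1$, and satisfies $\|b\xi-\xi b\|<\delta$ for $b\in F'$. Moreover,
$$
\|\xi-\zeta_n\|_2\leq\delta+\sum_j\|y_j\zeta_n-\zeta_ny_j\|_2,
$$
which is less than $2\delta$ for large $n$. This proves Step 2.

\emph{Step 3.} There is $\eta\in Z$, not necessarily real, with $\|\langle\eta,b\eta\rangle-b\|<\epsilon$ for $b\in F$.

This is standard. Choose cp maps $\alpha\colon B\to M_d$ and $\beta\colon M_d\to B$ with $\|\beta\alpha(b)-b\|<\epsilon$ on $F$. Write $\beta(e_{ij})=\sum_ly_{li}^*y_{lj}$. The map $\alpha$ corresponds to a positive functional on $M_d(B)$. As $M_d(B)$ acts faithfully on $L^2(B,\tau)^d$, this functional is a weak* limit of finite sums of vector functionals. So $\alpha$ is a point-norm limit of maps $b\mapsto[\sum_r\tau(x_{ri}^*bx_{rj})]_{ij}$ with $x_{ri}\in B$. For a good enough approximation, take the vector $\eta$ whose components, indexed by the pairs $(r,l)$, are $\sum_jx_{rj}\otimes y_{lj}$.

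\emph{Step 4.} Put $c_n=(1-\langle\xi_n,\xi_n\rangle)^{1/2}$. By Step 2, $\|c_n\|_2\to0$, and $\langle\xi_n,b\xi_n\rangle$ is asymptotic in norm to both $(1-c_n^2)b$ and $b(1-c_n^2)$. In particular, $\|c_nb-bc_n\|\to0$. Since $\|c_n(x\otimes y)_k\|=\|c_nx\|_2\|y\|$, we also have $\|c_n\eta^\sharp\|\to0$. Placing the two summands in disjoint sets of coordinates, form the real vector
$$
\xi_n'=\xi_n\oplus(\eta c_n+c_n\eta^\sharp).
$$
Then, in norm,
$$
\langle\xi_n',b\xi_n'\rangle-b=c_n\big(\langle\eta,b\eta\rangle-b\big)c_n+o(1).
$$
Thus $\xi_n'$ has the required property for large $n$.
\end{proof}

\section{Amalgamation over nuclear subalgebras}\label{sec:amalgamation}
We start with a ping-pong criterion for a pair of representations to be continuous in the reduced norm. It is a form of Hasegawa's universal property for the C*-algebra of the Bass--Serre tree \cite{Hasegawa}. We include a direct proof.

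\begin{lemma}\label{lem:pingpong}
Let $A=A_1*_BA_2$ be as in Section \ref{subsec:induced}. Let $\rho_i\colon A_i\to B(\cH)$, $i=1,2$, be unital representations that agree on $B$. Suppose that $P_1,P_2$ are projections with $P_1+P_2=1$ and
$$
P_i\rho_i(a)P_i=\rho_i(E_i(a))P_i,\qquad a\in A_i .
$$
Then $\rho_1$ and $\rho_2$ extend to a representation of $A$.
\end{lemma}

\begin{proof}
Let $\rho$ be the representation of the algebraic free product of $A_1$ and $A_2$ defined by $\rho_1$ and $\rho_2$. We must show that $\|\rho(x)\|\leq\|x\|_A$. We read the indices of $A_n$, $\rho_n$, $P_n$ and $X_n$ modulo $2$.

The hypothesis shows that $P_n$ commutes with $\rho_n(B)$. For $n\in\Z$, let $K_n$ be a copy of $P_n\cH$, so that $A_n$ acts on $K_n\oplus K_{n+1}\cong\cH$ through $\rho_n$. The hypothesis also shows that $a\otimes\xi\mapsto\rho_n(a)\xi$ is an $A_n$-equivariant isometry $X_n\otimes_BK_n\to K_n\oplus K_{n+1}$. Let $W_n$ be the orthogonal complement of its range. Then
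\begin{equation}\label{eq:wold}
K_n\oplus K_{n+1}=(X_n\otimes_BK_n)\oplus W_n,\qquad
K_{n+1}=(X_n^\circ\otimes_BK_n)\oplus W_n,
\end{equation}
as representations of $A_n$ and of $B$, respectively.

Let $\widehat\cH=\bigoplus_{n\in\Z}K_n$. Let $A_1$ act on the blocks $K_n\oplus K_{n+1}$ with $n$ odd, and $A_2$ on those with $n$ even. This defines a representation $\widehat\rho$ of the algebraic free product. The isometries
$$
V_N\colon\cH\to\widehat\cH,\qquad V_N\xi=N^{-1/2}(P_n\xi)_{n=1}^{2N},
$$
intertwine the actions of $A_1$. They intertwine the actions of $A_2$ except on the two end blocks, which contribute an error of at most $4\|a\|N^{-1/2}$ for $a\in A_2$. Letting $N\to\infty$, we get $\|\rho(x)\|\leq\|\widehat\rho(x)\|$.

Now let $\Pi$ be the representation of $A$ on $\operatorname{Ind}_BK_0\oplus\bigoplus_{m\geq0}\operatorname{Ind}_{A_m}W_m$. Iterating \eqref{eq:wold} gives, for $n\geq1$,
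$$
K_n=(X_{n-1}^\circ\otimes_B\cdots\otimes_BX_0^\circ\otimes_BK_0)\oplus
\bigoplus_{m=0}^{n-1}(X_{n-1}^\circ\otimes_B\cdots\otimes_BX_{m+1}^\circ\otimes_BW_m).
$$
This identifies $\bigoplus_{n\geq0}K_n$ with a subspace of the space of $\Pi$. No summand of $K_n$ has type $n$. So, by \eqref{eq:wold} and Section \ref{subsec:induced}, $\Pi(A_n)$ leaves $K_n\oplus K_{n+1}$ invariant and acts on it through $\rho_n$, for every $n\geq0$.

It follows that if $x$ is a sum of words of length at most $r$, then $\widehat\rho(x)$ and $\Pi(x)$ agree on $\bigoplus_{n\geq r}K_n$. The shift $n\mapsto n+2$ commutes with $\widehat\rho$, and a power of it moves any finitely supported vector into this subspace. Hence $\|\widehat\rho(x)\|\leq\|\Pi(x)\|\leq\|x\|_A$.
\end{proof}

To produce the projections $P_i$, we use an isometry that implements the expectations and whose real part lies in a finite algebra. This device comes from Ozawa \cite{Ozawa}, and from its relative version in \cite{GJKPR}. The point here is that one isometry implements $E_1$ and $E_2$ simultaneously.

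\begin{proposition}\label{prop:amalgamation}
In the setting of Theorem \ref{thm:criterion}, let $\pi_1$ and $\pi_2$ be models of $A_1$ and $A_2$ whose restrictions to $B$ are unitarily equivalent. Then $A_1*_BA_2$ has a model that extends $\pi_1$ and whose restriction to $A_2$ is unitarily equivalent to $\pi_2$.
\end{proposition}

\begin{proof}
We may assume that $\pi_1$ and $\pi_2$ have the same restriction $\pi$ to $B$. Let $\cL\subseteq\cT$ be the real linear span of the elements $x\ell_kx^*$, with $x\in\cQ$ and $k\in\N$. By polarization, $\cL$ contains $x\ell_ky+y^*\ell_kx^*$ for all $x,y\in\cQ$. If $v\in\cT^{\cU}$ is represented by a bounded sequence in $\cL$, then
\begin{equation}\label{eq:L}
v+v^*\in\cS^{\cU},\qquad \varphi^{\cU}(x^*vv^*x)=0\quad(x\in\QU).
\end{equation}

Define a linear map $Z\ni\xi\mapsto v_\xi\in\cT^{\cU}$ by $(x\otimes y)_k\mapsto\pi(x)\ell_k\pi(y)$. If $\xi$ is real, then $v_\xi=\frac12(v_\xi+v_{\xi^\sharp})$ is represented by a bounded sequence in $\cL$. For $a\in A_i$ and $x,x'\in B$ we have $\tau_i(x^*ax')=\tau_i(x^*E_i(a)x')$. So \eqref{eq:toeplitz} gives
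$$
v_\xi^*\pi_i(a)v_\xi=\pi(\langle\xi,E_i(a)\xi\rangle),\qquad a\in A_i .
$$
By Proposition \ref{prop:real} and a diagonal argument, there is $v\in\cT^{\cU}$, represented by a bounded sequence in $\cL$, such that
\begin{equation}\label{eq:v}
v^*\pi_i(a)v=\pi(E_i(a)),\qquad a\in A_i,\quad i=1,2.
\end{equation}
In particular, $v$ is an isometry. Expanding $(\pi(b)v-v\pi(b))^*(\pi(b)v-v\pi(b))$ shows that $v$ commutes with $\pi(B)$, and hence so does $C^*(v)$.

Set $P_1=vv^*$ and $P_2=1-vv^*$. In the classical Toeplitz algebra, and therefore in $C^*(v)$, we have
$$
P_2\,g(v+v^*)P_2=\Big(\int g\,d\nu\Big)P_2,\qquad g\in C([-2,2]),
$$
where $\nu$ is the semicircular distribution. Take $g(t)=\exp(2\pi i\,\nu([-2,t]))$ and $u=g(v+v^*)$. Then $u\in\cS^{\cU}$ is a unitary commuting with $\pi(B)$, and $P_2uP_2=0$, that is, $P_2u=P_2uP_1$.

Let $\rho_1=\pi_1$ and $\rho_2=\Ad(u)\circ\pi_2$. These maps agree on $B$. By \eqref{eq:v}, $P_1\pi_i(a)P_1=\pi(E_i(a))P_1$ for both values of $i$. Hence, for $a\in A_2$,
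$$
P_2\rho_2(a)P_2=P_2uP_1\pi_2(a)P_1u^*P_2=\pi(E_2(a))P_2uP_1u^*P_2=\pi(E_2(a))P_2 .
$$
Lemma \ref{lem:pingpong}, applied in a faithful representation of $\cT^{\cU}$, gives a *-homomorphism $\rho\colon A_1*_BA_2\to\cS^{\cU}$ extending $\rho_1$ and $\rho_2$.

Let us check that $\rho$ preserves the trace. The algebra $A_1*_BA_2$ is the closed linear span of $A_1$ and the elements $ay a'$, where $a,a'\in A_1$ and $y$ is an alternating product of elements of $\ker E_1$ and $\ker E_2$ that begins and ends in $\ker E_2$. The canonical trace vanishes on $aya'$. Since $\rho(c)P_i=P_{3-i}\rho(c)P_i$ for $c\in\ker E_i$, we have $P_2\rho(y)P_2=0$. By \eqref{eq:L}, the GNS vector $\Omega$ of $\varphi^{\cU}$ satisfies $\pi_1(a)\Omega=P_2\pi_1(a)\Omega$ for all $a\in A_1$. Thus
$$
\varphi^{\cU}(\rho(aya'))=\langle\pi_1(a^*)\Omega,P_2\rho(y)P_2\pi_1(a')\Omega\rangle=0,
$$
as desired. Finally, apply Lemma \ref{lem:retraction} to $D=C^*(\pi_1(A_1),\pi_2(A_2),u)$. The map $r\circ\rho$ is a model that restricts to $\pi_1$ on $A_1$ and to $\Ad(r(u))\circ\pi_2$ on $A_2$.
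\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Restricting a model to the two factors gives (i) $\Rightarrow$ (ii), and (ii) $\Rightarrow$ (iii) is clear. Proposition \ref{prop:amalgamation} gives (ii) $\Rightarrow$ (i). Together with Theorem \ref{thm:uniqueness}, it gives (iii) $\Rightarrow$ (i) when $B$ satisfies the UCT.
\end{proof}

\section{Prescribing the $K$-theory of a model}\label{sec:K}
Fix $(A,\tau)$, and let $\sigma$ be the infinite multiple of its GNS representation, acting on $\cH=L^2(A,\tau)\otimes\ell^2(\N)$. We first show that every model contains a copy of $\sigma$ with any prescribed infinitesimal multiplicity.

\begin{lemma}\label{lem:absorption}
Let $\pi$ be a model of $A$, and let $e\in\QU$ be a nonzero projection with $\tr^{\cU}(e)=0$. There is a *-homomorphism $\iota\colon\cK(\cH)\otimes\cQ\to\QU$ such that
\begin{enumerate}[(i)]
\item
$\pi(a)\iota(k)=\iota((\sigma(a)\otimes1)k)$ for all $a\in A$ and $k\in\cK(\cH)\otimes\cQ$,
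\item
$\tr^{\cU}\circ\iota=0$,
\item
$\iota_*(q)=q[e]$ for all $q\in\Q=K_0(\cK(\cH)\otimes\cQ)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In $\cT^{\cU}$ we have $\ell_k^*e\ell_k=\tr^{\cU}(e)=0$. Hence $\ell_k^*e=0$, and $\ell_ke=s_ke$ belongs to $\cS^{\cU}$. Apply Lemma \ref{lem:retraction} to $D=C^*(\pi(A),e,s_1,s_2,\ldots)$, and put $w_k=r(s_ke)\in\QU$. By \eqref{eq:toeplitz},
$$
w_k^*\pi(a)w_l=\delta_{kl}\tau(a)e,\qquad a\in A.
$$
Therefore $\hat a\otimes\delta_k\mapsto\pi(a)w_k$ extends to a linear map $W\colon\cH\to\QU$ with
$$
W(\xi)^*W(\eta)=\langle\xi,\eta\rangle e,\qquad \pi(a)W(\xi)=W(\sigma(a)\xi).
$$
Nonzero corners of $\cQ$ are isomorphic to $\cQ$, so there is a unital *-homomorphism $j\colon\cQ\to e\QU e$. Writing $\theta_{\xi,\eta}=\xi\langle\eta,\cdot\,\rangle$, define
$$
\iota(\theta_{\xi,\eta}\otimes x)=W(\xi)j(x)W(\eta)^* .
$$
This is a *-homomorphism on $\cK(\cH_0)\otimes\cQ$ for each finite dimensional $\cH_0\subseteq\cH$, so it extends to $\cK(\cH)\otimes\cQ$. Properties (i) and (ii) follow from the two identities for $W$. For a unit vector $\xi$, the projection $\iota(\theta_{\xi,\xi}\otimes1)$ is equivalent to $e$. Since $K_0(\QU)$ is torsion-free, this gives (iii).
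\end{proof}

Each class in $KK(A,\cQ)$ is represented by a Cuntz pair, that is, by *-homomorphisms $\alpha,\beta\colon A\to M(\cK\otimes\cQ)$, not necessarily unital, whose difference takes values in $\cK\otimes\cQ$. The C*-algebra
$$
\mathcal E_\beta=\{(a,\beta(a)+k):a\in A,\ k\in\cK\otimes\cQ\}
$$
is an extension of $A$ by $\cK\otimes\cQ$ with the two splittings $a\mapsto(a,\alpha(a))$ and $a\mapsto(a,\beta(a))$. Their difference on $K_0$ is the induced map $(\alpha,\beta)_*\colon K_0(A)\to\Q$.

\begin{proposition}\label{prop:perturbation}
Let $\pi$ be a model of $A$, let $z\in KK(A,\cQ)$ satisfy $z_*([1])=0$, and let $t\in I$. For every finitely generated subgroup $\Lambda\subseteq K_0(A)$, there is a model $\pi'$ of $A$ such that
$$
\pi'_*(x)=\pi_*(x)+z_*(x)\,t,\qquad x\in\Lambda.
$$
\end{proposition}

\begin{proof}
We may assume that $[1]\in\Lambda$ and $t\neq0$. Changing the signs of both $z$ and $t$ if necessary, we may also assume that $t=[e]$, with $e$ as in Lemma \ref{lem:absorption}.

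Identify $\cK$ with $\cK(\cH\oplus\cH)$, and put $\beta=(\sigma\oplus0)\otimes1\colon A\to M(\cK\otimes\cQ)$. We claim that there is a Cuntz pair $(\alpha,\beta)$ with $(\alpha,\beta)_*=z_*$ on $\Lambda$. Let $(\alpha_0,\beta_0)$ represent $z$. The unital extension of $\sigma\oplus0$ to the forced unitization of $A$ is faithful, and its range contains no nonzero compact operators. As $\cQ$ is nuclear, Kasparov's absorption theorem \cite[Theorem 6]{Kasparov} gives unitaries $U_n$ between the underlying Hilbert $\cQ$-modules such that $\beta_n=\Ad(U_n)\circ(\beta_0\oplus\beta)$ satisfies
$$
\beta_n(a)-\beta(a)\in\cK\otimes\cQ,\qquad\|\beta_n(a)-\beta(a)\|\to0\qquad(a\in A).
$$
Put $\alpha_n=\Ad(U_n)\circ(\alpha_0\oplus\beta)$. Then $(\alpha_n,\beta)$ is a Cuntz pair, and
$$
(\alpha_n,\beta)_*=(\alpha_n,\beta_n)_*+(\beta_n,\beta)_*=z_*+(\beta_n,\beta)_* .
$$
If $p$ is a projection in a matrix algebra over $A$, then $(\beta_n,\beta)_*[p]=0$ as soon as $\|\beta_n(p)-\beta(p)\|<1$. Since $\Lambda$ is finitely generated, $\alpha=\alpha_n$ proves the claim for large $n$.

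Let $\tilde\iota\colon\cK\otimes\cQ\to M_2(\QU)$ be the amplification of the map from Lemma \ref{lem:absorption}, and let $\tilde\pi=\pi\oplus0$. Then $\tilde\pi(a)\tilde\iota(k)=\tilde\iota(\beta(a)k)$, so
$$
\mathcal E_\beta\to M_2(\QU),\qquad(a,\beta(a)+k)\mapsto\tilde\pi(a)+\tilde\iota(k),
$$
is a *-homomorphism. Its compositions with the two splittings are $\tilde\pi$ and the *-homomorphism
$$
\psi(a)=\tilde\pi(a)+\tilde\iota(\alpha(a)-\beta(a)).
$$
Hence $\psi_*=\pi_*+\iota_*\circ(\alpha,\beta)_*$, and $\psi_*(x)=\pi_*(x)+z_*(x)t$ for $x\in\Lambda$. By Lemma \ref{lem:absorption} (ii), we have $(\mathrm{Tr}\otimes\tr^{\cU})\circ\psi=\tau$. Finally, $[\psi(1)]=[1]$ because $z_*([1])=0$. By cancellation, there is a partial isometry from $\psi(1)$ to $1\oplus0$. Conjugating $\psi$ by it gives the model $\pi'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prescribe}]
By Lemma \ref{lem:local}, we may assume that $\Lambda$ is finitely generated. Since $KK(\cQ,\cQ)=\Q$, the maps $z_*|_\Lambda$, for $z\in KK(A,\cQ)$, form a $\Q$-linear subspace of $\Hom(\Lambda,\Q)$. By hypothesis, this subspace separates the points of the finite dimensional space $\Lambda\otimes\Q$. So it is all of $\Hom(\Lambda,\Q)$.

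Let $\pi$ be any model of $A$. The homomorphism $f-\pi_*|_\Lambda$ takes values in $I$ and vanishes at $[1]$. Choose a basis $t_1,\ldots,t_m$ of the $\Q$-linear span of its range. By the previous paragraph, there are $z_1,\ldots,z_m\in KK(A,\cQ)$ such that
$$
f(x)-\pi_*(x)=\sum_{j=1}^m(z_j)_*(x)\,t_j,\qquad x\in\Lambda.
$$
Linear independence gives $(z_j)_*([1])=0$ for each $j$. Now apply Proposition \ref{prop:perturbation} $m$ times.
\end{proof}

To compare models of different algebras, we fix once and for all a $\Q$-linear section $\mathfrak s\colon\R\to K_0(\QU)$ of $\tr^{\cU}_*$ with $\mathfrak s(1)=[1]$.

\begin{definition}
A model $\pi$ of $(A,\tau)$ is balanced on a subgroup $\Lambda\subseteq K_0(A)$ if $\pi_*=\mathfrak s\circ\tau_*$ on $\Lambda$. A model of a group $G$ is balanced on a subgroup $H\leq G$ if it is balanced on the image of $K_0(C_r^*(H))$.
\end{definition}

\begin{corollary}
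In the setting of Theorem \ref{thm:criterion}, suppose that $A_1$, $A_2$ and $B$ satisfy the UCT. If $A_1$ and $A_2$ are MF, then so is $A_1*_BA_2$.
\end{corollary}

\begin{proof}
By the UCT, $KK(A_i,\cQ)\to\Hom(K_0(A_i),\Q)$ is surjective. So Theorem \ref{thm:prescribe} gives a model of $A_i$ that is balanced on all of $K_0(A_i)$. These two models satisfy Theorem \ref{thm:criterion} (iii).
\end{proof}

\section{Graphs of groups}\label{sec:groups}
For a group $G$, let $\Lambda_G\subseteq K_0(C_r^*(G))$ be the range of the Baum--Connes assembly map $\mu_G$. Assembly is natural for inclusions of groups, and it is an isomorphism for amenable groups by the theorem of Higson and Kasparov \cite{HK}. So $\Lambda_G$ contains $[1]$, as well as the image of $K_0(C_r^*(H))$ for every amenable subgroup $H\leq G$.

\begin{proposition}\label{prop:balanced}
Let $G$ be an MF group.
\begin{enumerate}[(i)]
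\item
If $G$ has a $\gamma$-element, then it has a model that is balanced on every amenable subgroup.
\item
The same is true if $G$ is finitely generated and PMF.
\item
In general, $G$ has a model that is balanced on every torsion-free amenable subgroup $H$ such that $\HH_{4k}(H;\Q)\to\HH_{4k}(G;\Q)$ is zero for all $k\geq1$.
\end{enumerate}
\end{proposition}

Exact groups embed coarsely in a Hilbert space \cite[Chapter 5]{BO}, and coarsely embeddable groups have a $\gamma$-element by Tu's theorem \cite{Tu05}.

\begin{proof}
(i) We use the following results of Meyer and Nest \cite[Theorems 5.2 and 8.2, and Section 9]{MN}. There are a separable $G$-C*-algebra $\mathsf P$ and a Dirac morphism $\mathsf D\in KK^G(\mathsf P,\C)$ whose reduced descent
$$
d\in KK(\mathsf P\rtimes_rG,C_r^*(G))
$$
induces the assembly map. The algebra $\mathsf P$ lies in the localizing subcategory generated by the algebras $C_0(G/F)$ with $F$ finite, so $\mathsf P\rtimes_rG$ satisfies the UCT. If $G$ has a $\gamma$-element, then $\mathsf D$ has a left inverse. By descent, $d$ then has a left inverse $d'\in KK(C_r^*(G),\mathsf P\rtimes_rG)$.

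Let $x=d_*(y)\in\Lambda_G$ have infinite order. Then so does $y$, and the UCT gives $z'\in KK(\mathsf P\rtimes_rG,\cQ)$ with $z'_*(y)\neq0$. The class $z=z'\circ d'$ satisfies $z_*(x)=z'_*(y)\neq0$. Thus Theorem \ref{thm:prescribe} applies to $\Lambda_G$ and $f=\mathfrak s\circ\tau_*$.

(ii) Let $\pi_n\colon G\to U(d_n)$ be representations inducing a model. They separate the points of $G$, so $G$ is residually finite by Malcev's theorem. By Lemma \ref{lem:local}, it suffices to find a model that is balanced on the subgroup generated by given elements $x_1,\ldots,x_m\in\Lambda_G$.

By \cite{BHS}, $x_j$ is the index of an equivariant twisted Dirac operator $D_j$ on a proper cocompact $G$-manifold $M_j$ without boundary. Let $\tilde x_j\in K_0(C^*(G))$ be its index in the full group C*-algebra. The stabilizers in the $M_j$ are finite and fall into finitely many conjugacy classes. So there is a normal subgroup $N\leq G$ of finite index that acts freely on every $M_j$. Let $\bar D_j$ be the induced operator on the closed manifold $M_j/N$. By Fell's absorption principle, the representations
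$$
\pi_n'=\pi_n\otimes\lambda_{G/N}\cong\operatorname{Ind}_N^G(\pi_n|_N)
$$
also induce a model $\pi'$ of $G$. The integer $(\pi_n')_*(\tilde x_j)$ is the index of $\bar D_j$ twisted by a flat bundle of rank $d_n$. Flat bundles have trivial rational Chern classes, so the Atiyah--Singer theorem and Atiyah's $L^2$-index theorem \cite{Atiyah} give
$$
(\pi_n')_*(\tilde x_j)=d_n\operatorname{Index}(\bar D_j)=d_n[G:N]\,\tau_*(x_j).
$$
Dividing by $\dim\pi_n'=d_n[G:N]$, we find that $\pi'_*(x_j)$ is the constant sequence with rational value $\tau_*(x_j)$. This is $\mathfrak s(\tau_*(x_j))$.

(iii) Let $c$ be the conjugate-linear *-automorphism of $C_r^*(G)$ that fixes the group elements. Let $c'$ be the one of $\QU$ given by entrywise conjugation of matrices; it acts trivially on $K_0(\QU)$. Given a model $\pi$, consider the model $\pi'=\pi\oplus(c'\circ\pi\circ c)$, with values in $M_2(\QU)\cong\QU$. Then $\pi'_*=\frac12(\pi_*+\pi_*c_*)$. As $\tau_*c_*=\tau_*$, the homomorphism $\delta=\pi'_*-\mathfrak s\circ\tau_*$ satisfies
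$$
\delta\circ c_*=\delta,\qquad\delta([1])=0.
$$
Let $\nu_G\colon K_0(BG)\to K_0(C_r^*(G))$ be the assembly map for free actions. It commutes with complex conjugation, because the Mishchenko bundle is the complexification of a real bundle. Under the Chern character
$$
K_0(BG)\otimes\Q\cong\bigoplus_{k\geq0}\HH_{2k}(G;\Q),
$$
conjugation acts on $\HH_{2k}$ by $(-1)^k$, and $\nu_G$ maps $\HH_0$ to the multiples of $[1]$. So $\delta\circ\nu_G$ vanishes on $\HH_0$ and on every $\HH_{4k+2}$. If $H$ is as in the statement, it follows that $\delta\circ\nu_G$ vanishes on the image of $K_0(BH)$. Since $H$ is torsion-free and amenable, $\nu_H=\mu_H$ is surjective. Thus $\delta$ vanishes on the image of $K_0(C_r^*(H))$.
\end{proof}

We reduce HNN extensions to amalgamated free products by Ueda's $2\times2$ matrix trick \cite{Ueda}.

\begin{lemma}\label{lem:hnn}
Let $H\leq G$ be amenable, let $\theta\colon H\to G$ be an injective homomorphism, and let
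$$
\Gamma=\langle G,t\mid t\theta(h)t^{-1}=h\text{ for }h\in H\rangle .
$$
Every model $\pi$ of $G$ that is balanced on $H$ and on $\theta(H)$ extends to a model of $\Gamma$.
\end{lemma}

\begin{proof}
We identify group elements with the corresponding unitaries. In $M_2(C_r^*(\Gamma))$, put $T=\operatorname{diag}(1,t)$ and
$$
A_1=M_2(C_r^*(G)),\qquad A_2=T^*M_2(C_r^*(H))T .
$$
Both contain the diagonal subalgebra $B=C_r^*(H)\oplus C_r^*(\theta(H))$. Let $E$ be the trace preserving expectation of $M_2(C_r^*(\Gamma))$ onto $B$; it is faithful. The kernel of $E|_{A_2}$ is densely spanned by the elements $hte_{12}$ and $t^{-1}he_{21}$ with $h\in H$. The kernel of $E|_{A_1}$ is densely spanned by the elements $ge_{ij}$ with $g\in G$, where $g\notin H$ if $i=j=1$ and $g\notin\theta(H)$ if $i=j=2$.

An alternating product of such elements, with at least one factor from $A_2$, is either zero or of the form $\gamma e_{ij}$. Here $\gamma$ is a word involving $t^{\pm1}$ that has no subword $tgt^{-1}$ with $g\in\theta(H)$ and no subword $t^{-1}gt$ with $g\in H$. By Britton's lemma, $\gamma\notin G$, so $E(\gamma e_{ij})=0$. Thus $A_1$ and $A_2$ are free over $B$. They generate $M_2(C_r^*(\Gamma))$, and so $M_2(C_r^*(\Gamma))\cong A_1*_BA_2$.

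The models $\pi|_H$ and $\pi\circ\theta$ of $H$ both induce $\mathfrak s\circ\tau_*$ on $K_0$. By Theorem \ref{thm:uniqueness}, there is a unitary $w\in\QU$ with $w\pi(\theta(h))w^*=\pi(h)$ for $h\in H$. Put $V=\operatorname{diag}(1,w)$, and define models of $A_1$ and $A_2$ in $M_2(\QU)\cong\QU$ by
$$
\pi_1=\id_{M_2}\otimes\pi,\qquad\pi_2(T^*xT)=V^*\pi_1(x)V .
$$
They agree on $B$. By Proposition \ref{prop:amalgamation}, $\pi_1$ extends to a model of $M_2(C_r^*(\Gamma))$. Its $(1,1)$ corner is a model of $\Gamma$ extending $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The group $\Gamma$ is an increasing union of fundamental groups of finite connected subgraphs of groups, and the MF property passes to increasing unions. So we may assume that the graph is finite. By Proposition \ref{prop:balanced}, each vertex group $G_v$ has a model $\pi_v$ that is balanced on all of its edge subgroups.

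Choose a maximal tree. Then $\Gamma$ is built from one vertex group by amalgamating the others along the edges of the tree, one at a time, and then forming an HNN extension for each remaining edge. We claim that the group obtained at each stage has a model whose restriction to each vertex group $G_v$ already present is unitarily equivalent to $\pi_v$. Such a model is balanced on all edge subgroups of these vertex groups. If the next step is an amalgamation over $H$, then the two models of $H$ both induce $\mathfrak s\circ\tau_*$ on $K_0$, and Theorem \ref{thm:uniqueness} and Proposition \ref{prop:amalgamation} provide the next model. If it is an HNN extension, Lemma \ref{lem:hnn} does. The claim, and the theorem, follow by induction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
(i) Amenable groups are exact, and they are MF by \cite{TWW}. Apply Theorem \ref{thm:main} (i).

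(ii) The facts about $3$-manifolds used below can be found in \cite{AFW}. The MF property passes to subgroups, and to finite index overgroups by induction of representations. A compact manifold is a retract of its double. So, passing to the double and to the orientation cover, we may assume that the manifold is closed and orientable. By the prime and JSJ decompositions and geometrization, its fundamental group is that of a finite graph of groups whose edge groups are trivial or $\Z^2$, and whose vertex groups come from finite volume hyperbolic or Seifert fibered manifolds. By Theorem \ref{thm:main} (iii), it suffices to show that these vertex groups are MF.

In the hyperbolic case, they virtually embed in right-angled Artin groups by the theorems of Agol and Wise, so they are MF by \cite{MT}. A Seifert fibered manifold is finitely covered by an orientable circle bundle over a compact orientable surface $\Sigma$. If $\Sigma$ has boundary, the fundamental group of the bundle is a right-angled Artin group $\mathbb F_n\times\Z$. If $\Sigma$ is a sphere, it is cyclic. Otherwise, cutting $\Sigma$ along a nonseparating curve exhibits it as an HNN extension of $\mathbb F_n\times\Z$ over $\Z^2$, which is MF by Theorem \ref{thm:main}.
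\end{proof}

\begin{remark}\label{rem:remaining}
By Theorem \ref{thm:criterion}, Hayes's conjecture for given $G_1$, $G_2$ and $H$ is equivalent to the existence of models of $G_1$ and $G_2$ that agree on $K_0(C_r^*(H))$. Balanced models cannot be avoided in this problem. Let $L=(\Z\rtimes\Z/2)^n$ be a product of infinite dihedral groups. The coordinate reflections of $\Z^n$ are implemented by elements of $L$, and the coinvariants of their action on $K_0(C_r^*(\Z^n))\otimes\Q$ are spanned by $[1]$. So every model of $L$ is balanced on $\Z^n$. Consequently, for an MF group $G$ containing $\Z^n$, the group $G*_{\Z^n}L$ is MF if and only if $G$ has a model that is balanced on $\Z^n$.

Proposition \ref{prop:balanced} (iii) provides such a model for $n\leq3$. For $n\geq4$, we do not know whether one exists for every MF group $G$. The corresponding question for finite subgroups is also left open.
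\end{remark}

\end{document}
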